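\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Quasiregular extensions in codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every quasiregular map $\s^n\to\s^n$ extends to a quasiregular map $\s^m\to\s^m$ whenever $m\ge n+3$. We also show that a non-constant quasiregular map $\R^n\to\R^n$ has bounded local index if and only if it has a quasiregular extension $\R^m\to\R^m$ for which $\R^n$ is isolated in its own preimage. There are no assumptions on the branch set. For these maps, this answers the extension question of V\"ais\"al\"a with three additional dimensions in place of one. The extensions are obtained by deforming a hyperbolic filling of the map into a piecewise linear branched cover with finitely many local models.
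\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the extension of quasiregular maps to spaces of higher dimension. For homeomorphisms the question is settled: each quasiconformal map $\R^n\to\R^n$ is the restriction of a quasiconformal map $\R^{n+1}\to\R^{n+1}$. After the work of Beurling and Ahlfors \cite{BA} on the line, this was proven by Ahlfors \cite{Ahl} for $n=2$, by Carleson \cite{Car} for $n=3$, and by Tukia and V\"ais\"al\"a \cite{TV} for all $n$.

Recall that a continuous map $f$ between oriented Riemannian $n$-manifolds, $n\ge 2$, is \emph{$K$-quasiregular} if it belongs to $W^{1,n}_{\mathrm{loc}}$ and
\begin{equation}\label{QR}\tag{QR}
\|Df\|^n\le KJ_f
\end{equation}
almost everywhere. If $f$ is not constant, it is discrete, open, and sense-preserving. Its \emph{local index} $i(x,f)$ is the least multiplicity of $f$ in a neighborhood of $x$, and its \emph{branch set} $B_f$ is the set where $i(x,f)>1$. Our reference for the theory is Rickman's monograph \cite{Ri}.

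V\"ais\"al\"a \cite{Va} asked whether each quasiregular map $\R^n\to\R^n$ extends to a quasiregular map $\R^{n+1}\to\R^{n+1}$. This question and its analog for spheres motivate the work of Lindquist and Pankka \cite{LP}. The product $f\times\id$ is quasiregular only if $f$ has \emph{bounded length distortion} (BLD), that is, $f$ changes the lengths of paths by a bounded factor. Extensions have been constructed for Alexander maps by Rickman \cite{Ri85}, Drasin and Pankka \cite{DP}, and Pankka and Wu \cite{PW}, and for classes of rational maps by Mayer \cite{May}, Martin \cite{Mar}, and Meyer and M\"unch \cite{MM}.

In the plane, the Sto\"ilow factorization reduces the question to holomorphic maps. For $n\ge3$ there is no such factorization, and the branch set may be wild \cite{HR}. A general quasiregular map $\s^n\to\s^n$ has a harmonic extension to the hyperbolic space, by Pankka and Souto \cite{PS}, and a vertically quasi-isometric extension to hyperbolic fillings, by \cite{LP}. These results do not give quasiregular maps. To our knowledge, for $n\ge3$ no general quasiregular extension theorem was available in any codimension.

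\subsection{Extension of quasiregular maps}

Our first main theorem gives such an extension in codimension three. We regard $\s^n$ as a great sphere in $\s^m$ and $\R^n$ as a subspace of $\R^m$.

\begin{thm}\label{thm:sphere}
Let $n\ge2$ and $m\ge n+3$. Each non-constant quasiregular map $f\colon\s^n\to\s^n$ extends to a quasiregular map $F\colon\s^m\to\s^m$ satisfying $F^{-1}\s^n=\s^n$.
\end{thm}

Together with a theorem of Guo and Williams \cite{GW}, this characterizes quasiregular maps as traces.

\begin{cor}\label{cor:trace}
Let $n\ge2$ and $m\ge n+3$. A non-constant map $\s^n\to\s^n$ is quasiregular, up to a reflection, if and only if it is the restriction of a quasiregular map $F\colon\s^m\to\s^m$ satisfying $F^{-1}\s^n=\s^n$.
\end{cor}

Our second main theorem treats entire maps, which may have infinite degree. Condition (2) is a local form of the condition $F^{-1}\s^n=\s^n$. In codimension one, it holds for extensions which preserve the half-spaces.

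\begin{thm}\label{thm:entire}
Let $n\ge2$ and $m\ge n+3$, and let $f\colon\R^n\to\R^n$ be a non-constant $K$-quasiregular map. Then the following conditions are equivalent:
\begin{enumerate}
\item $\mu=\sup_x i(x,f)$ is finite;
\item $f$ extends to a quasiregular map $F\colon\R^m\to\R^m$ for which $O\cap F^{-1}\R^n=\R^n$ for some neighborhood $O$ of $\R^n$.
\end{enumerate}
If \textup{(1)} holds, the distortion of $F$ may be bounded in terms of $m$, $K$, and $\mu$.
\end{thm}

Condition (1) holds for all maps of finite multiplicity and for transcendental maps such as the Zorich map. The implication from (2) to (1) holds for every $m>n$.

\begin{remark}
These theorems do not settle V\"ais\"al\"a's question as posed, which is the case $m=n+1$. The case $m=n+2$ is not covered either; see Remark \ref{rmk:codim}. For entire maps of unbounded local index we prove only that extensions satisfying (2) do not exist.
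\end{remark}

\subsection{Rectification of hyperbolic fillings}

Both theorems follow from a result which turns a coarse extension into a quasiregular one. In its simplest form it reads as follows.

\begin{thm}\label{thm:intro-rect}
Let $n,d\ge2$ and let $\varphi\colon\Hy^{n+1}\to\Hy^{n+1}$ be uniformly continuous, discrete, open, and sense-preserving. Suppose that the preimage of each unit ball is covered by a fixed number of unit balls. Then there is a sense-preserving BLD self-map of $\Hy^{n+1}\times\s^d$ whose first component is at bounded distance from $\varphi$.
\end{thm}

The sphere supplies additional sheets. We multiply $\varphi$ by a winding map of $\s^d$ and approximate the product by a piecewise linear map, which in general has folds. We then cancel each piece of negative orientation against a nearby positive sheet. This gives a branched cover, but it adds infinitely many $1$-handles to the domain. Finally we remove the handles by surgery on the branch set. The approximation does not follow the branch set of $\varphi$, and thus its structure plays no role.

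Several ingredients have classical origins. Replacing a negative simplex by its complement is Alexander's construction \cite{Ale}. In dimension three, Berstein and Edmonds \cite{BE} and Edmonds \cite{Edm} extend and deform maps to branched covers when there are enough sheets. Band surgery on a branch set is familiar from Montesinos \cite{Mon}. The control of distortion by finitely many local models is due to Carleson \cite{Car} and Tukia and V\"ais\"al\"a \cite{TV}.

\subsection{Structure of the article}

Part \ref{part:prelim} contains the construction of the fillings (Section \ref{sec:fillings}), their piecewise linear approximation (Section \ref{sec:PL}), and two lemmas on branched covers (Section \ref{sec:arcs}). In Part \ref{part:ext} we remove the folds (Section \ref{sec:folds}) and the handles (Section \ref{sec:handles}). The main theorems are proven in Section \ref{sec:boundary}.

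\section*{Notation}

Throughout, $n\ge2$, $m\ge n+3$, and $q=m-n$. We write $z=(x,y)\in\R^n\times\R^q=\R^m$ and identify $\R^n$ with $P=\R^n\times\{0\}$. We denote by $Y$ the set $\R^m\setminus P$ with the length element $|dz|/|y|$. The map $(x,r\theta)\mapsto((x,r),\theta)$ is an isometry from $Y$ onto $\Hy^{n+1}\times\s^{q-1}$, where $\Hy^{n+1}$ is the upper half-space. Balls without a subscript are Euclidean.

The winding map $w_k\colon\s^{q-1}\to\s^{q-1}$ is $(\rho e^{i\vartheta},\xi)\mapsto(\rho e^{ik\vartheta},\xi)$. We abbreviate piecewise linear by PL, and use general position, regular neighborhoods, and isotopy extension as in Rourke and Sanderson \cite{RS}.

\part{Preliminaries on hyperbolic fillings and branched covers}\label{part:prelim}

\section{Hyperbolic fillings of quasiregular maps}\label{sec:fillings}

We use a continuous form of the hyperbolic filling in \cite{LP}; a similar formula is the starting point of \cite{TV}. An entire map of bounded local index has bounded multiplicity below a scale which depends on the location. We record this scale as follows.

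A \emph{cutoff} is a non-increasing $\frac1{10}$-Lipschitz function $\ell\colon[0,\infty)\to(0,1]$, or the function $\ell\equiv\infty$. Given a cutoff, let
\[
s(x,r)=\min\{r,\ell(|x|+r)\}.
\]

\begin{defn}
A continuous, discrete, open, and sense-preserving map $\varphi=(\varphi',t)\colon\Hy^{n+1}\to\Hy^{n+1}$ is an \emph{$\ell$-filling} if there is $C\ge1$ for the following.
\begin{itemize}
\item[(F1)] The map $\varphi$ is uniformly continuous from the metric $|d\zeta|/s(\zeta)$ to the hyperbolic metric.
\item[(F2)] For each $x_0\in\R^n$ and each hyperbolic unit ball $V$, the set $\varphi^{-1}V\cap B((x_0,0),\ell(|x_0|))$ is covered by $C$ hyperbolic unit balls.
\item[(F3)] If $\ell$ is finite, then $\varphi'(x,r)$ does not depend on $r$ and, for $r<r'$,
\[
\log\frac{t(x,r')}{t(x,r)}\ge\frac1C\int_r^{r'}\frac{d\rho}{s(x,\rho)}-C.
\]
\end{itemize}
\end{defn}

We begin with standard distortion estimates. Let $\omega(x,r)=\diam f\bar B(x,r)$.

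\begin{lemma}\label{lemma:distortion}
Let $f\colon B(x,4r)\to\R^n$ be a non-constant $K$-quasiregular map of multiplicity at most $\mu$. Then there are $C\ge1$ and $\kappa>0$, depending only on $n$, $K$, and $\mu$, for which, for $0<\lambda\le1$,
\[
\omega(x,\lambda r)\le C\lambda^\kappa\omega(x,r),\qquad
\omega(x,2r)\le C\omega(x,r),\qquad
\omega(x,r)^n\le C\int_{B(x,r)}J_f.
\]
\end{lemma}

\begin{proof}
The first estimate is the H\"older continuity of bounded quasiregular maps \cite[III.1.11]{Ri}.

Let $\rho$ be the maximum of $|f-f(x)|$ on $\bar B(x,2r)$. By lifting a ray from a point where it is attained, we find a continuum $E\subset B(x,3r)$ of diameter at least $r/2$ on which $|f-f(x)|\ge\rho$. The paths joining $\bar B(x,r)$ to $E$ in $B(x,4r)$ form a family $\Gamma$ of modulus $M(\Gamma)\ge c_n>0$. If $\rho>\omega(x,r)$, the $K_O$-inequality \cite[II.2.4]{Ri} gives
\[
c_n\le K\mu M(f\Gamma)\le K\mu C_n\bigl(\log(\rho/\omega(x,r))\bigr)^{1-n}.
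\]
This proves the second estimate. The third follows from the second and the oscillation inequality $\omega(x,r/2)^n\le C_n\int_{B(x,r)}\|Df\|^n$ for monotone Sobolev functions.
\end{proof}

\begin{prop}\label{prop:entire-filling}
Let $f\colon\R^n\to\R^n$ be a non-constant $K$-quasiregular map of local index at most $\mu$. Then there are a finite cutoff $\ell$ and an $\ell$-filling $\varphi(x,r)=(f(x),t(x,r))$ for which $t(x,r)\to0$ locally uniformly as $r\to0$. The constants and the modulus of continuity depend only on $n$, $K$, and $\mu$.
\end{prop}

\begin{proof}
By local compactness, there is a finite cutoff for which $f$ has multiplicity at most $\mu$ in each ball $B(x,20\ell(|x|))$. Let $\bar r=\min\{r,\ell(|x|)\}$ and
\[
t(x,r)=\omega(x,\bar r)\exp\Bigl(\int_{|x|}^{|x|+r}\frac{d\rho}{\ell(\rho)}\Bigr).
\]
Then $(x,r)\mapsto(x,t(x,r))$ is a sense-preserving homeomorphism of $\Hy^{n+1}$, and $\varphi$ is this homeomorphism followed by $f\times\id$. Thus $\varphi$ is discrete, open, and sense-preserving.

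Suppose that $|(x,r)-(x',r')|\le\lambda s(x,r)$, where $\lambda\le1/10$. Since $s(x,r)\le\bar r$, the balls $\bar B(x,\bar r)$ and $\bar B(x',\bar r')$ have Hausdorff distance at most $2\lambda\bar r$. By Lemma \ref{lemma:distortion}, both $|f(x)-f(x')|$ and $|\omega(x,\bar r)-\omega(x',\bar r')|$ are at most $C\lambda^\kappa\omega(x,\bar r)$. The gradient of the integral is at most $2/\ell(|x|+r)$, so the integral changes by at most $C\lambda$. This proves (F1).

Let $(x_j,r_j)$ be hyperbolically $1$-separated points of the set in (F2), and let $(w,\tau)$ be the center of $V$. Then $\omega(x_j,r_j)\simeq t(x_j,r_j)\simeq\tau$ and $fB(x_j,r_j)\subset B(w,C\tau)$. If two of the balls $B(x_j,r_j)$ meet, their radii are comparable by the first two estimates of Lemma \ref{lemma:distortion}. Hence these balls have bounded overlap. They lie in $B(x_0,2\ell(|x_0|))$, so
\[
\sum_j\tau^n\le C\sum_j\int_{B(x_j,r_j)}J_f\le C\mu|B(w,C\tau)|.
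\]
This bounds the number of points and proves (F2).

Finally, $s(x,\rho)=\ell(|x|+\rho)$ for $\rho\ge\ell(|x|)$. Thus
\[
\int_r^{r'}\frac{d\rho}{s(x,\rho)}\le\log\frac{\bar r'}{\bar r}+\int_r^{r'}\frac{d\rho}{\ell(|x|+\rho)},
\]
and (F3) follows from the first estimate of Lemma \ref{lemma:distortion}.
\end{proof}

\begin{prop}\label{prop:sphere-filling}
Each non-constant quasiregular map $f$ of $\s^n=\partial\Hy^{n+1}$ into itself extends continuously to an $\infty$-filling.
\end{prop}

\begin{proof}
We use the ball model and define $\omega$ in the chordal metric. Fix $r_0<1/2$ with $\omega(\xi,20r_0)<1/10$ for all $\xi\in\s^n$. Let $\tau(\xi,r)=\omega(\xi,r)$ for $r\le r_0$, and extend $\tau(\xi,\cdot)$ affinely to $[r_0,1]$ with $\tau(\xi,1)=1$. Since $f$ is open, $\tau(\xi,\cdot)$ is strictly increasing. Hence
\[
\varphi((1-r)\xi)=(1-\tau(\xi,r))f(\xi)
\]
is a sense-preserving homeomorphism of the ball followed by the cone over $f$. For $r\le r_0$, conditions (F1) and (F2) follow as in Proposition \ref{prop:entire-filling}, with stereographic charts and $\mu=\deg f$. The rest of the ball is compact.
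\end{proof}

\section{Piecewise linear approximation}\label{sec:PL}

Fix an $\ell$-filling $\varphi$ and an integer $k\ge1$. Let $X$ be the set $\R^m\setminus P$ with the length element $|dz|/s(z)$, where $s(z)=s(x,|y|)$. We consider the map
\[
G\colon X\to Y,\qquad G(x,r\theta)=\bigl(\varphi'(x,r),\,t(x,r)w_k(\theta)\bigr).
\]
It is uniformly continuous by (F1). The \emph{data} are $m$, $k$, the modulus of continuity in (F1), and the constant in (F2) and (F3). A quantity is \emph{bounded} if it has a bound depending only on the data. The positive constants $C$ and $c$ depend only on the data.

\subsection{Cubes and simplices}

For a small $\varepsilon>0$, tile $X$ by the maximal dyadic cubes $Q$ satisfying $\diam Q\le\varepsilon\min_Qs$. From now on, a \emph{cube} is one of these. Since $s$ is $1$-Lipschitz, $\side(Q)\simeq s$ on $Q$, and the sides of touching cubes differ at most by a factor of two.

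We triangulate the faces of the cubes in the order of increasing dimension. A face which is a union of smaller faces inherits their triangulation, and any other face is coned from its center. At most $\nu=\nu(m)$ simplices meet a given cube. It is important that $\nu$ does not depend on $\varepsilon$ or $k$. Unless stated otherwise, a simplex is an $m$-simplex.

Let $z_Q=(x_Q,y_Q)$ be the center of $Q$, and let $t_Q$ be the power of two satisfying $t_Q\le\dist(G(z_Q),P)<2t_Q$. We fix $\varepsilon$, depending on the data, so that $|G-G(z_Q)|\le10^{-4}t_Q$ on $Q$ and on the cubes touching it.

On $B(x_0,\ell(|x_0|))$, where $x_0\in P$, we have $s(z)\simeq|y|$. Thus, by (F2), for each ball $V\subset Y$ of radius $L$,
\begin{equation}\label{eq:mult}
G^{-1}V\cap B(x_0,\ell(|x_0|))\ \text{meets at most $C(L)$ cubes.}
\end{equation}
We call cubes $Q$ and $Q'$ \emph{related} if $d_Y(G(z_Q),G(z_{Q'}))\le1$ and both lie in one ball $B(x_0,\ell(|x_0|)/4)$ with $x_0\in P$. If $Q$ lies in such a ball, all cubes related to it lie in $B(x_0,\ell(|x_0|))$. By \eqref{eq:mult}, each cube is related to a bounded number of cubes.

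\begin{lemma}\label{lemma:generic}
There are a bounded integer $b$ and a map $g\colon X\to Y$, affine on each simplex, with the following properties.
\begin{enumerate}
\item For each cube $Q$, we have $gQ\subset B(G(z_Q),t_Q/50)$, and the vertices in $Q$ are mapped into $2^{-b}t_Q\Z^m$.
\item The map $g$ is injective on each simplex, and each cube contains a simplex on which $g$ reverses orientation.
\item If $m+1$ pairwise disjoint $(m-1)$-simplices lie in pairwise related cubes, their images have no common point.
\end{enumerate}
\end{lemma}

\begin{proof}
Injectivity on a simplex follows from the non-vanishing of a determinant in the images of its vertices. The same is true for each instance of (3), since $m+1$ generic hyperplanes have no common point. These are non-zero polynomials of bounded degree, and each vertex occurs in a bounded number of them.

We choose the images one at a time so that none of the polynomials becomes identically zero in the remaining variables. At each step it suffices to avoid the zeros of one non-zero polynomial of bounded degree. This is possible in any ball of radius $10^{-4}t_Q$ with a point of a sufficiently fine dyadic lattice.

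We first treat the vertices $v$ which are not centers of cubes, and choose $g(v)$ within $10^{-4}t_Q$ of $G(v)$ for some $Q\ni v$. For a center $z_Q$, fix a simplex in $Q$. The images of its other vertices span a hyperplane which passes within $10^{-3}t_Q$ of $G(z_Q)$. We choose $g(z_Q)\in B(G(z_Q),t_Q/50)$ on the side of this hyperplane which makes the orientation negative.
\end{proof}

We call a simplex \emph{positive} or \emph{negative} according to the sign of $J_g$ on it. The convex set $B(G(z_Q),t_Q/50)$ contains both $GQ$ and $gQ$, and its diameter in $Y$ is less than $1/20$.

\subsection{Configurations of finite type}

Fix a point $o_Q\in t_Q\Z^n\times\{0\}$ nearest to $G(z_Q)$. To \emph{normalize at $Q$} is to apply the similarities
\[
z\mapsto(z-z_Q)/\side(Q)\qquad\text{and}\qquad w\mapsto(w-o_Q)/t_Q
\]
in the domain and in the target, respectively. The second is an isometry of $Y$.

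A \emph{configuration} consists of the triangulated cubes, the quantities $t_Q$ and $o_Q$, the map $g$, and possibly further compact polyhedra, PL maps, and labels. Each of these is attached to a cube and located within bounded distance of it. The configuration has \emph{finite type} if, for each $R$, its part within distance $R$ of $Q$, normalized at $Q$, belongs to a finite list depending only on $R$ and the data. Here distance may be measured by the number of cubes in a chain, which is comparable to $1+d_X$.

The initial configuration has finite type. Indeed, for $Q'$ near $Q$ the numbers $t_{Q'}/t_Q$ and $|o_{Q'}-o_Q|/t_Q$ are bounded, and the normalized vertices and their images lie in a bounded part of a fixed lattice. We use the following two observations repeatedly.
\begin{itemize}
\item[(FT1)] A positive number determined by the normalized configuration within bounded distance of a cube lies between $c$ and $C$.
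\item[(FT2)] Suppose that an object is to be chosen within bounded distance of each cube, subject to conditions on the normalized configuration within bounded distance. If we make one choice for each member of the finite list, the enlarged configuration has finite type. If nearby objects must be disjoint, we color the cubes with a bounded number of colors, so that cubes of equal color are far apart, and treat one color at a time.
\end{itemize}
In the last case, the distance bound has to be independent of the earlier choices. This will be so in each application.

\section{Double arcs}\label{sec:arcs}

Let $W$ be an oriented PL $m$-manifold. A PL map $p\colon W\to\R^m$ is a \emph{PL branched cover} if it is injective and sense-preserving on each simplex of some triangulation. Such a map is discrete and open. A point is \emph{regular} if $p$ is a local homeomorphism there; all points off the $(m-2)$-skeleton are regular.

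Near an interior point of an $(m-2)$-simplex, $p$ has in PL coordinates the form
\[
v_l\times\id\colon D^2\times D^{m-2}\to D^2\times D^{m-2},
\]
where $v_l$ is the cone over an $l$-fold covering of the circle. If $l\ge2$, we call the origin a \emph{winding point of order $l$}. A path in the target \emph{ends radially} there if, in such coordinates, it ends with a radius of $D^2\times\{0\}$.

\begin{defn}
A PL circle in $W$ is a \emph{double arc} if it is the union of two lifts of an embedded PL arc, their two common end points are winding points of order two at which the arc ends radially, and all its other points are regular.
\end{defn}

Surgery on a double arc is compatible with the branched cover.

\begin{lemma}\label{lemma:surgery}
A double arc has arbitrarily small regular neighborhoods $U\cong\s^1\times D^{m-1}$ for which $p|_{W\setminus\inte U}$ extends to a PL branched cover of
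\[
(W\setminus\inte U)\cup(D^2\times\s^{m-2}).
\]
The new piece is mapped onto $pU$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the double arc. Take a fine triangulation in which $p$ is simplicial near $\lambda$ and $p\lambda$ is a subcomplex. Let $U$ and $B$ be corresponding second derived neighborhoods of $\lambda$ and $p\lambda$. Then $B$ is a ball and $p\colon U\to B$ is a double cover branched over two $(m-2)$-balls, one at each end of the arc. The pair formed by $B$ and these balls is a boundary connected sum of two unknotted ball pairs. Hence $p|_U$ is equivalent to the quotient map of $\s^1\times D^{m-1}$ by the involution $\iota$ which reflects one coordinate in each factor.

The involution $\iota$ acts on all of
\[
\partial(D^2\times D^{m-1})=(\s^1\times D^{m-1})\cup(D^2\times\s^{m-2})
\]
as a half-turn, so the quotient of this sphere is a PL sphere. The quotient of the first piece is a ball. Hence so is the quotient of the second \cite[3.13]{RS}. Its boundary is identified with $\partial B$, and we extend this identification conically to a homeomorphism onto $B$. The resulting map $D^2\times\s^{m-2}\to B$ is the required extension.
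\end{proof}

We next give a criterion for a loop to be represented by a double arc. Let $A$ be a finite subset of a fiber $p^{-1}(y_0)$. A PL path $\alpha$ starting at $y_0$ is a \emph{link} if
\begin{itemize}
\item it has lifts from all points of $A$, and these consist of regular points except possibly for their ends; and
\item two specified lifts, from distinct points $a,b\in A$, end at the same winding point, where $\alpha$ ends radially.
\end{itemize}
The lift from $a$ followed by the reverse of the lift from $b$ is a path from $a$ to $b$. We call this path and its reverse the \emph{passages} of $\alpha$.

\begin{lemma}\label{lemma:links}
Suppose that $\#A\ge3$ and that the passages of finitely many links connect all points of $A$. Suppose that the links have distinct end points, and that no link meets any of these before its own end. Let $O$ be an open set containing all their lifts from $A$, and let $\lambda$ be a loop composed of passages. Then $p$ can be changed in finitely many small balls in $O$, without changing the images of these balls, to a PL branched cover which has a double arc in $O$ freely homotopic to $\lambda$ in $O$.
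\end{lemma}

\begin{proof}
We first arrange that each link ends in a single branching of order two. Take small coordinates at the winding point of a link $\alpha$, in which $p=v_l\times\id$ and $\alpha$ ends with a radius. Let $e$ be the inner half of this radius. Its two specified lifts form an arc in $D^2$. Cut $D^2$ along this arc and reglue the sides crosswise. The result is again a disk, and we obtain a PL branched cover $u\colon D^2\to D^2$ which agrees with $v_l$ near the boundary. Under $u$, the two specified lifts of the outer half of the radius end at a winding point of order two, and the other lifts end at regular points.

The maps $u$ on the top, $v_l$ on the bottom, and $v_l\times\id$ on the side form a branched cover of $\partial(D^2\times[0,1])$. Its cone is a branched cover $\hat u$ of $D^2\times[0,1]$. Write $D^{m-2}$ as the union of a smaller ball and a collar $[0,1]\times\s^{m-3}$. Replace $p$ by $u\times\id$ over the smaller ball and by $\hat u\times\id$ over the collar, and delete $e$ from $\alpha$. The map is unchanged on the boundary of the coordinate ball, and the homotopy classes of the passages in $O$ are unchanged. We do this for every link.

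Call a link a \emph{bridge} if its lifts from $A$ lie in $O$, the winding point has order two, and all its other lifts from $A$ end at regular points. The given links are now bridges. For distinct $a,b\in A$, let $\B(a,b)$ be the set of homotopy classes in $O$ of passages of bridges from $a$ to $b$. We claim that, for distinct $a,b,c\in A$,
\begin{equation}\label{eq:compose}
\B(a,b)\B(b,c)\subset\B(a,c).
\end{equation}
Let $\alpha$ be a bridge for $a,b$ and let $\alpha'$ be a bridge for $b,c$. Let $\hat\alpha'$ be the loop which follows $\alpha'$ almost to its end, circles once around the branch values, and returns. Its lifts from $b$ and $c$ are homotopic to the passages of $\alpha'$. Its lifts from the other points of $A$ are null-homotopic loops. Therefore $\hat\alpha'\alpha$ is a bridge for $a,c$, and its passage is the product of the two given passages. This proves \eqref{eq:compose}.

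Since the passages connect $A$, all sets $\B(a,b)$ are non-empty. Next, for $b\ne a$ and $c\ne a$,
\begin{equation}\label{eq:triple}
\B(a,b)\B(b,a)\B(a,c)\subset\B(a,c).
\end{equation}
If $b\ne c$, apply \eqref{eq:compose} twice, starting from the right. If $b=c$, choose a third point $d\in A$ and $\beta\in\B(d,a)$. Let $\beta_1\beta_2\beta_3$ be a product as on the left of \eqref{eq:triple}. Three applications of \eqref{eq:compose} give $\beta\beta_1\beta_2\beta_3\in\B(d,b)$. Multiplication by $\beta^{-1}\in\B(a,d)$ now gives \eqref{eq:triple}.

By induction on the number of factors, each product of passages from $a$ to $b\ne a$ belongs to $\B(a,b)$. Indeed, we use \eqref{eq:compose} if the last passage does not start at $a$, and \eqref{eq:triple} if it does.

Let $a$ be the base point of $\lambda$ and let $\beta$ be a passage from $a$ to some $b$. Then both $\lambda\beta$ and $\beta$ are represented by bridges. The reverse of one bridge followed by the other is a path with two lifts which form a loop freely homotopic to $\lambda$. We slide its ends slightly along the branch values to make them distinct, and perturb it to an embedded arc. This is possible since $m\ge3$. The two lifts then form a double arc.
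\end{proof}

\part{Extensions}\label{part:ext}

\section{Removal of folds}\label{sec:folds}

We keep the notation of Section \ref{sec:PL} and reformulate Theorem \ref{thm:intro-rect} as follows.

\begin{thm}\label{thm:rect}
There is $k_0=k_0(m)$ with the following property. If $\varphi$ is an $\ell$-filling and $k\ge k_0$, then there is a PL branched cover $F\colon X\to\R^m$ of finite type for which $F(z)\in Y$ whenever $|y|\le c\,\ell(|x|)$.
\end{thm}

In this section we construct the branched cover on a manifold with handles. To \emph{attach a handle} to $X$ is to remove the interiors of two disjoint PL balls and to identify their boundaries by a PL homeomorphism. The resulting sphere is the \emph{seam} of the handle.

\begin{prop}\label{prop:folds}
For $k\ge k_0(m)$ there are an oriented PL manifold $W$, obtained from $X$ by attaching handles, and a PL branched cover $p\colon W\to\R^m$ with the following properties.
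\begin{enumerate}
\item The removed balls are pairwise disjoint, the two balls of each handle are at bounded distance from each other, and the configuration has finite type.
\item Each cube contains three regular points of $p$ with a common image in $Y$.
\item We have $p(z)\in Y$ whenever $|y|\le c\,\ell(|x|)$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Flips}

We will tile each negative simplex by convex polytopes $D$, called \emph{cells}. For each cell we will choose a convex polytope $\Delta_D^+$ containing $\Delta_D=gD$ in its interior. Fix also a convex polytope $C_D\subset\inte D$. The sets $D\setminus\inte C_D$ and $\Delta_D^+\setminus\inte\Delta_D$ are collars. Thus $g|_{\partial D}$ extends to a PL homeomorphism
\[
h_D\colon D\setminus\inte C_D\to\Delta_D^+\setminus\inte\Delta_D.
\]
Since $g|_D$ reverses orientation and $h_D$ covers the other side of $\partial\Delta_D$, the map $h_D$ is sense-preserving. We define $p=g$ on the positive simplices and $p=h_D$ on $D\setminus\inte C_D$.

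A \emph{partner} of $D$ is a PL ball $C_D'$ which $p$ maps onto $\Delta_D^+$, and which lies in the interior of a positive simplex or of a set $D'\setminus C_{D'}$. Suppose that the cells have pairwise disjoint partners. We remove the interiors of $C_D$ and $C_D'$ and identify the points of $\partial C_D$ and $\partial C_D'$ which have the same image. The two sides of the seam are mapped to the two sides of $\partial\Delta_D^+$. Hence the resulting manifold $W$ is oriented and $p$ is a PL branched cover of $W$.

It remains to choose the cells and their partners. We use the winding of the sphere near $P$, and the growth of $t$ away from $P$.

\subsection{Normal domains}

Color the negative simplices with a bounded number of colors $1,2,\ldots$ so that distinct simplices in related cubes have different colors. Let $\sigma\subset Q$ be a negative simplex of color $j$. Let
\[
V_\sigma=B_{\Hy}\bigl(\varphi(x_Q,|y_Q|),3j\bigr)\times\s^{q-1}\subset Y,
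\]
and let $U_\sigma$ be the component of $G^{-1}V_\sigma$ containing $Q$.

\begin{lemma}\label{lemma:normal}
There are constants $R$ and $\delta\in(0,1)$, depending only on the data, for the following. If $|y_Q|<\delta\ell(|x_Q|)$, then
\[
U_\sigma\subset B_X(z_Q,R)\subset B_X(z_Q,4R)\subset B(x_Q,\ell(|x_Q|)/4),
\]
and the degree of $g|_{U_\sigma}$ at each point of $gQ$ is at least $k$.
\end{lemma}

\begin{proof}
By \eqref{eq:mult}, there is a bounded $R$ for which connected subsets of $G^{-1}V_\sigma\cap B(x_Q,\ell(|x_Q|))$ have diameter less than $R/2$ in $X$. Since $s(z)\le|y|$, we have $B_X(z_Q,4R)\subset B(x_Q,e^{4R}|y_Q|)$. The inclusions follow with $\delta=e^{-4R}/4$.

In particular, $U_\sigma=U_0\times\s^{q-1}$, where $U_0$ is a relatively compact component of the preimage of a ball under $\varphi$. The map $\varphi$ is proper and has positive degree on $U_0$. Thus $G\colon U_\sigma\to V_\sigma$ has degree at least $k$. The linear homotopy from $G$ to $g$ moves points by less than $1/20$ in $Y$, and hence on $\partial U_\sigma$ it misses $gQ$. The claim follows.
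\end{proof}

\subsection{Partners far from the subspace}

Suppose that $\ell$ is finite. For each cube with $|y_Q|\ge\delta\ell(|x_Q|)$, choose a signed coordinate vector $e\in\{0\}\times\R^q$ maximizing $\langle z_Q,e\rangle$, and consider the ray $\{z_Q+\tau e\colon\tau\ge0\}$. Along this ray, $x$ is constant and $|y|$ increases at rate at least $q^{-1/2}$. Each of these rays is contained in a maximal one, and we keep only the maximal rays. A cube is \emph{outer} if it meets one of them, and \emph{inner} otherwise. If $\ell\equiv\infty$, all cubes are inner.

Lemma \ref{lemma:normal} applies to all inner cubes, and $|y|>c\,\ell(|x|)$ on all outer cubes.

Each cube meets a bounded number of rays. Indeed, along the ray from $z_Q$ we have $s\le\ell(|x_Q|+|y_Q|)\le s(z_Q)/\delta$. Hence $\side(Q)\ge c\side(Q')$ for each cube $Q'$ met by the ray. The ray therefore lies on a coordinate line of a dyadic grid of mesh comparable to $\side(Q')$. Only a bounded number of such lines meet $Q'$, and each line carries at most two maximal rays.

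Let $Q$ be an outer cube meeting exactly $j$ rays. It contains at least one and at most $\nu$ negative simplices. We cut each of them into at least four simplices by dividing one edge into equal parts, so that the total number of pieces is $4\nu j$. These are the cells in $Q$. We label them bijectively by the pairs $(\gamma,i)$, where $\gamma$ is a ray meeting $Q$ and $1\le i\le4\nu$. For each of these cells, let
\[
\Delta_D^+=\Delta_Q^+=o_Q+[-4t_Q,4t_Q]^m.
\]

List the cubes $Q_0,Q_1,\ldots$ which meet a ray $\gamma$ in the order of first contact. By (F3), there is a bounded $J$ for which $t_{Q_{j+J}}\ge100m\,t_{Q_j}$ for all $j$. Also by (F3), $\varphi'$ has a constant value along $\gamma$, and each coordinate of this value is within $t_{Q_j}$ of the corresponding coordinate of $o_{Q_j}$. Since $\dist(gQ,P)\ge t_Q/2$ for each cube, it follows that
\[
\Delta_{Q_j}^+\subset\inte\Delta_{Q_{j+J}}^+\setminus gQ_{j+J}.
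\]
For a cell $D\subset Q_j$ labeled $(\gamma,i)$, let $D^*$ be the cell in $Q_{j+J}$ with the same label. We take $C_D'=h_{D^*}^{-1}\Delta_D^+$. The map $D\mapsto D^*$ is injective, so these partners are pairwise disjoint. They lie in negative simplices and are at bounded distance from their cells.

\subsection{Partners near the subspace}

Let $\sigma$ be a negative simplex of color $j$ in an inner cube $Q$, and let $\pi_j$ be the $j$th odd prime. The \emph{grid of $\sigma$} consists of the coordinate hyperplanes
\[
\{w\in\R^m\colon w_i=2^{-b_j}t_Q(u+1/\pi_j)\},\qquad u\in\Z,\quad 1\le i\le m.
\]
The cells of $\sigma$ are the preimages under $g|_\sigma$ of the closed $m$-dimensional pieces into which this grid cuts $g\sigma$. We now choose the bounded integers $b_1<b_2<\cdots$.

For a cell $D\subset\sigma$, let $\mathcal S_D$ be the set of simplices which meet $U_\sigma$ and whose images meet $\Delta_D$. If such a simplex lies in a cube $Q'$, then $GQ'$ is within $1/10$ of $G(z_Q)$ in $Y$. Hence $Q'\subset U_\sigma$ and $1/2\le t_{Q'}/t_Q\le2$. By Lemma \ref{lemma:normal}, these cubes are pairwise related.

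Call $\sigma'\in\mathcal S_D$ \emph{critical} if $g(\partial\sigma')$ meets $\Delta_D$. By Lemma \ref{lemma:generic}(3) and (FT1), we may choose $b_1$ so large that $\Delta_D$ meets the images of at most $m$ pairwise disjoint $(m-1)$-simplices in $U_\sigma$. A maximal such family has at most $m^2$ vertices, and each critical simplex contains one of them. Thus
\begin{equation}\label{eq:critical}
\mathcal S_D\ \text{contains at most $m^2\nu$ critical simplices.}
\end{equation}
We also take $b_1$ so large that the interior of $g\sigma$ always contains a vertex of the grid.

The negative simplices in $\mathcal S_D$ have distinct colors, and hence their grids use distinct primes. Therefore no two of these grids share a hyperplane. Among the grids with colors less than $j$, distinct parallel hyperplanes are at distance at least $2^{-b_{j-1}-1}\pi_j^{-2}t_Q$. We choose $b_j$ so that $2^{-b_j}t_Q$ is less than this distance. Then $\Delta_D$ meets at most one of these hyperplanes in each coordinate direction. Consequently,
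\begin{equation}\label{eq:walls}
\Delta_D\ \text{meets the grids of at most $m$ simplices of color less than $j$ in $\mathcal S_D$.}
\end{equation}

\begin{lemma}\label{lemma:matching}
Let $k>2m^2\nu+m2^m+3^m$. To each cell $D\subset\sigma$ in an inner cube we can assign a positive simplex $\sigma_D^+\subset U_\sigma$ so that $\Delta_D\subset\inte g\sigma_D^+$, and so that $\Delta_D\cap\Delta_{D'}=\emptyset$ whenever $D\ne D'$ and $\sigma_D^+=\sigma_{D'}^+$.
\end{lemma}

\begin{proof}
We treat the colors in increasing order, and the cells of one color in any order. Let $D\subset\sigma$ be the next cell and let $j$ be its color. Let $n_+$ and $n_-$ be the numbers of positive and negative non-critical simplices in $\mathcal S_D$. The image of each of these contains $\Delta_D$ in its interior. We compute the degree at a generic point of $\Delta_D$. By Lemma \ref{lemma:normal} and \eqref{eq:critical},
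\[
n_+\ge k+n_--m^2\nu.
\]

A positive simplex in $\mathcal S_D$ is unavailable only if it has been assigned to an earlier cell $D'\subset\sigma'$ with $\Delta_{D'}\cap\Delta_D\ne\emptyset$. In this case $U_{\sigma'}$ meets $U_\sigma$. If $\sigma'$ has color $j$, then its cube is related to that of $\sigma$ by Lemma \ref{lemma:normal}, and so $\sigma'=\sigma$. If $\sigma'$ has a smaller color, then $V_{\sigma'}\subset V_\sigma$. Hence $U_{\sigma'}\subset U_\sigma$ and $\sigma'\in\mathcal S_D$.

We count these cells $D'$. There are at most $n_-+m^2\nu$ negative simplices in $\mathcal S_D$. The simplex $\sigma$ contributes at most $3^m$ cells. A simplex of smaller color contributes at most one cell if its grid misses $\Delta_D$, and at most $2^m$ otherwise. By \eqref{eq:walls}, the total is at most
\[
n_-+m^2\nu+m2^m+3^m<n_+.
\]
Thus a simplex $\sigma_D^+$ is available.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:folds}]
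Let $k_0=2m^2\nu+m2^m+3^m+1$. The cells, the assignment $D\mapsto D^*$, and the assignment $D\mapsto\sigma_D^+$ involve only a bounded number of possibilities near each cube. Thus they have finite type.

For the cells in inner cubes, the preimages of the sets $\Delta_D$ in the simplices $\sigma_D^+$ are pairwise disjoint and lie in the interiors of these simplices. By (FT1), this remains true if $\Delta_D$ is replaced by its dilate $\Delta_D^+$ about its barycenter, by a fixed factor close to one. We take these enlarged preimages as the partners. They lie in positive simplices, so they are disjoint from the partners of the cells in outer cubes. We choose $C_D$ and $h_D$ by (FT2). This gives $W$ and $p$ and proves (1).

In an inner cube, $\Delta_D^+\subset g\sigma_D^+\subset Y$. This proves (3).

Each cube contains a negative simplex, and this simplex contains four cells $D_1,\ldots,D_4$ with a common point $v$. Near $v$, the map $h_{D_i}$ covers a neighborhood of $g(v)$ in $\R^m\setminus\inte\Delta_{D_i}$. Hence a generic point of $\Delta_{D_1}$ near $g(v)\in Y$ has regular preimages in $D_2$, $D_3$, and $D_4$. This proves (2).
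\end{proof}

\section{Removal of handles}\label{sec:handles}

Let $p\colon W\to\R^m$ be as in Proposition \ref{prop:folds}, with seams $\Sigma_i$. We measure distances between points of $W$ in $X$; the ambiguity on the seams is bounded. Although $p$ may have infinite multiplicity, lifts of paths in $Y$ are controlled.

\begin{lemma}\label{lemma:lifting}
For each $L$ there is $R(L)$, depending only on $L$ and the data, for the following. Each PL path in $Y$ which starts at $p(z)$ and has length at most $L$ has a lift from $z$, and all such lifts stay within distance $R(L)$ of $z$.
\end{lemma}

\begin{proof}
The map $p$ is injective on each simplex of a triangulation and has finite type. Thus a path in $W$ which starts in $Q$, and whose image has Euclidean length at most $c\,t_Q$, stays within bounded distance of $Q$. Also $\dist(p(z),P)\le Ct_Q$ for $z\in Q$. Hence there is $c'>0$, depending only on the data, for which a path of length $c'$ in $Y$ starting at $p(z)$ has Euclidean length at most $c\,t_Q$. The bound follows by dividing the path into pieces of length $c'$. Since the lifts stay in a compact set, maximal lifts are total.
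\end{proof}

For each handle, join its two balls by a PL arc of bounded diameter in $X$ which misses all other removed balls and closes up in $W$. This gives a circle $\lambda_i$ which crosses $\Sigma_i$ once, transversally, and misses the other seams. By general position and (FT2), we may take these circles pairwise disjoint and of finite type.

\begin{lemma}\label{lemma:chains}
For each $i$ and each locally finite PL graph $\Gamma'\subset W$, there are a set $A$ and links as in Lemma \ref{lemma:links} with the following properties.
\begin{enumerate}
\item The union $\Gamma_i$ of the lifts of the links from $A$ lies in $p^{-1}Y$ and misses $\Gamma'$.
\item The circle $\lambda_i$ is freely homotopic to a loop composed of passages.
\item The set $\Gamma_i$ and this homotopy lie within bounded distance of $\Sigma_i$. The bound does not depend on $\Gamma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
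Choose regular points $a,b,c$ near $\Sigma_i$ with a common image $y_0\in Y$. Choose paths from $a$ to $b$ and from $a$ to $c$, and a loop at $a$ freely homotopic to $\lambda_i$. Since $p^{-1}P$ has codimension at least three, we may take these three paths in $p^{-1}Y$. By (FT2) and (FT1), their images are loops of bounded length in $Y$.

The space $Y=\Hy^{n+1}\times\s^{q-1}$ is homogeneous and simply connected. Hence each of these loops contracts to $y_0$ through loops based at $y_0$ of length less than a bounded number $L$. Let $W_0$ be a compact polyhedron of bounded diameter whose interior contains all points within distance $R(2L)$ of $a$. Triangulate so that $p|_{W_0}$ is simplicial, and let $B$ be the image of the $(m-2)$-skeleton of $W_0$.

We perturb $y_0$, the paths, and the three contractions slightly. We may then assume that the contractions are PL and miss both $p(\Gamma'\cap W_0)$ and the $(m-3)$-skeleton of $B$. We may also assume that they cross $B$ transversally, at finitely many distinct points, and that each loop in a contraction meets $B$ at most once. The initial loops miss $B$.

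Let $(H_\tau)_{\tau\in[0,1]}$ be one of the contractions. If $H_\tau$ misses $B$, it has a unique lift from $a$, by Lemma \ref{lemma:lifting}. Between the exceptional values of $\tau$, this lift varies continuously and its end point is fixed. At an exceptional value, the lifts have limits from both sides. These limits are lifts of $H_\tau$ which agree up to the point over $B$. If they differ after that point, the reversed tail of $H_\tau$ is a link, and the two limits differ by its passage, up to homotopy. The lift of $H_1$ is constant. Hence the original path is homotopic in $W_0$ to a product of passages.

Let $A$ consist of all end points which occur for the three contractions. It contains $a$, $b$, and $c$, and it is connected by the passages. A lift of a link from a point of $A$ is the last part of a lift from $a$ of a path of length at most $2L$. Thus it lies in $W_0$. The links have distinct end points and meet $B$ only there. Hence these lifts are regular except at their ends, and the hypotheses of Lemma \ref{lemma:links} hold.
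\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
All choices below are made by (FT2). By Lemma \ref{lemma:chains}, we may choose the sets $\Gamma_i$ pairwise disjoint and disjoint from all circles $\lambda_j$. Take pairwise disjoint small neighborhoods $O_i\subset p^{-1}Y$ of the sets $\Gamma_i$ which miss these circles. We apply Lemma \ref{lemma:links} in all $O_i$ simultaneously. This gives a PL branched cover of $W$ with pairwise disjoint double arcs $\lambda_i'\subset O_i$. Each $\lambda_i'$ is freely homotopic to $\lambda_i$ within bounded distance of $\Sigma_i$.

Since $m\ge5$, general position turns these homotopies into pairwise disjoint embedded annuli. Each annulus is the track of an isotopy of a circle of codimension at least three. This isotopy extends to an ambient isotopy supported near the annulus. We obtain a PL homeomorphism $h\colon W\to W$ of finite type, moving points by a bounded distance, for which $h\lambda_i'=\lambda_i$ for all $i$.

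Let $E_i$ be pairwise disjoint regular neighborhoods of the sets $\Sigma_i\cup\lambda_i$. Apply Lemma \ref{lemma:surgery} to each $\lambda_i'$, with $U_i\subset O_i$ so small that $hU_i\subset\inte E_i$. We obtain a manifold $W'$ and a PL branched cover $p'\colon W'\to\R^m$.

We claim that $W'$ is homeomorphic to $X$. By means of $h$, it is obtained from $W$ by a surgery on each $\lambda_i$ inside $E_i$. The manifold $E_i$ is $\s^1\times\s^{m-1}$ with an open ball removed, and $\lambda_i$ is a circle factor. Since $\s^1\times\s^{m-1}$ is the double of a regular neighborhood of this circle, surgery with any framing turns it into a sphere. Thus the surgery turns $E_i$ into a ball.

On the other hand, cutting $E_i$ along $\Sigma_i$ and restoring the two removed balls also gives a ball. It is a regular neighborhood in $X$ of two balls joined by an arc. Hence the identity outside the sets $E_i$ extends, by coning, to a sense-preserving PL homeomorphism from $X$ to the surgered manifold. Together with $h^{-1}$, this gives a homeomorphism $\Phi\colon X\to W'$.

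Let $F=p'\circ\Phi$. This is a PL branched cover of finite type. The map $\Phi$ moves points by a bounded distance, and the modified parts of $p$ have images in $Y$. Thus the last claim follows from Proposition \ref{prop:folds}(3), with a smaller constant $c$.
\end{proof}

\begin{remark}\label{rmk:codim}
The assumption $q\ge3$ is used in Lemma \ref{lemma:chains}, where $Y$ has to be simply connected. For $q=2$, each map homotopic to $G$ factors through the $k$-fold covering of $Y=\Hy^{n+1}\times\s^1$, and the additional sheets are of no help.
\end{remark}

\section{Extension to the boundary}\label{sec:boundary}

Let $F$ be the map in Theorem \ref{thm:rect}, with $k=k_0$. After normalization at $Q$, the restriction $F|_Q$ is one of finitely many PL maps with positive Jacobian. Hence $F$ is quasiregular on $X$ with bounded distortion, and it has bounded multiplicity on each cube. If $FQ\subset Y$, the normalized image is one of finitely many compact subsets of $Y$. Thus, after decreasing $c$,
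\begin{equation}\label{eq:close}
d_Y(F(z),G(z))\le C\qquad\text{for }|y|\le c\,\ell(|x|).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:intro-rect}]
The map $\varphi$ is an $\infty$-filling. Let $m=n+d+1$. Then $X=Y=\Hy^{n+1}\times\s^d$, and \eqref{eq:close} holds everywhere. On $Q$, all singular values of $DF$ are comparable to $t_Q/\side(Q)$, and $\dist(F,P)\simeq t_Q$. Thus $F$ is BLD.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Identify $\s^m$ with $\R^m\cup\{\infty\}$ and $\s^n$ with $P\cup\{\infty\}$ by a M\"obius map. Let $\varphi$ be the filling in Proposition \ref{prop:sphere-filling}, and extend $F\colon Y\to Y$ by $F=f$ on $\s^n$. A sequence in $Y$ tends to a point of $\s^n$ if and only if its projection to $\Hy^{n+1}$ does. Hence $F$ is continuous by \eqref{eq:close}, and $F^{-1}\s^n=\s^n$.

By \eqref{eq:close} and \eqref{eq:mult}, $F$ has finite multiplicity on $Y$. Thus, in the spherical metric,
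\[
\int_Y\|DF\|^m\le C\int_YJ_F<\infty.
\]
In conformal charts which flatten $\s^n$, almost every line parallel to a coordinate axis misses $\s^n$, and $F$ is locally Lipschitz on such lines. Hence $F\in W^{1,m}$, and $F$ is quasiregular on $\s^m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trace}]
A reflection of $\s^n$ extends to a rotation of $\s^m$, so one direction is Theorem \ref{thm:sphere}. For the other, recall that a continuous map is a \emph{branched quasisymmetry} if, for some homeomorphism $\eta$ of $[0,\infty)$, it satisfies $\diam fE'\le\eta(\diam E'/\diam E)\diam fE$ for all intersecting continua $E$ and $E'$. By a theorem of Guo and Williams \cite{GW}, in the form \cite[Theorem 1.1]{LP}, a non-constant map between closed oriented Riemannian manifolds of equal dimension is quasiregular if and only if it is a discrete, open, and sense-preserving branched quasisymmetry.

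Thus $F$ is a discrete branched quasisymmetry, and so is its restriction to $\s^n$. The restriction is open, since $F^{-1}\s^n=\s^n$. A discrete and open self-map of $\s^n$ is sense-preserving or sense-reversing. The claim follows from the same theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entire}]
Suppose that (1) holds. Let $\varphi$ be the filling in Proposition \ref{prop:entire-filling}, and extend $F\colon X\to\R^m$ by $F=f$ on $P$. By \eqref{eq:close}, we have $|F(z)-(f(x),0)|\le Ct(x,|y|)$ near $P$. Hence $F$ is continuous. By \eqref{eq:close} and \eqref{eq:mult}, each point of $P$ has a neighborhood $B$ for which $F$ has finite multiplicity on $B\setminus P$. As in the proof of Theorem \ref{thm:sphere}, $F$ is quasiregular on $\R^m$. Its distortion depends only on $m$, $K$, and $\mu$. Condition (2) holds with $O=\{|y|<c\,\ell(|x|)\}$.

Suppose now that (2) holds; here it suffices that $m>n$. For $x\in P$, let $U\subset O$ be a normal neighborhood of $x$ for $F$, so small that $f$ has multiplicity at most $i(x,f)$ in $U\cap P$. For each $w\in P\cap FU$, all preimages of $w$ in $U$ lie in $P$, and
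\[
i(x,F)=\sum_{x'\in U\cap f^{-1}(w)}i(x',F).
\]
If $x\notin B_f$, the sum has one term. Hence $i(\cdot,F)$ is locally constant on $P\setminus B_f$. This set is connected, so the index has a constant value $l$ on it. For general $x$ we choose $w$ outside the null set $fB_f$ and obtain
\[
i(x,F)\le l\,i(x,f).
\]

By \cite[Theorem III.4.7]{Ri}, applied to $F$ and to $f$, there are $A,B>0$ for which
\[
A|x'-x|^{(K_O(F)i(x,F))^{1/(m-1)}}\le|f(x')-f(x)|\le B|x'-x|^{(i(x,f)/K_I(f))^{1/(n-1)}}
\]
for $x'\in P$ near $x$. Here $K_O$ and $K_I$ are the outer and inner dilatations. Comparing the exponents gives
\[
i(x,f)^{m-n}\le K_I(f)^{m-1}\bigl(l\,K_O(F)\bigr)^{n-1}.
\]
The right side does not depend on $x$. This proves (1).
\end{proof}

\end{document}
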